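\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\ch}{\mathrm{char}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
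\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\wW}{\widetilde{W}}

\begin{document}

\title[Reduced singularities of nested Hilbert schemes]{Reduced singularities of nested Hilbert schemes\\ and the failure of Murphy's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nested Hilbert scheme $\Hilb^{(n_1,\ldots,n_s)}(S)$ parametrizes chains of finite subschemes of a smooth surface $S$. A few such schemes are known to have mild singularities, while those with many steps are reducible and have components of different dimensions. We prove a structure theorem that covers all of them. In any characteristic, every irreducible component other than the smoothable one is generically non-reduced. In characteristic $0$, a nested Hilbert scheme is Cohen--Macaulay at every point where it is reduced, and it is reduced if and only if it is irreducible. In particular, nested Hilbert schemes of surfaces do not satisfy Murphy's law. The main tool is a lower bound for tangent spaces, obtained by comparing a Lagrangian subspace in Koszul cohomology with the tangent spaces to Hilbert--Samuel strata. We also compute the dimension of $\Hilb^{(n,n-1,\ldots,1)}(S)$ for every $n$, and use it to show that our conclusions are optimal.
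\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth connected surface. By a theorem of Fogarty \cite{Fogarty}, the Hilbert scheme of points $\Hilb^n(S)$ is smooth and irreducible. Hilbert schemes in higher dimension behave in the opposite way. Vakil \cite{Vakil} showed that many of them satisfy \emph{Murphy's law}: up to smooth factors, they exhibit every singularity of finite type over $\Z$. Jelisiejew \cite{Pathologies} proved a version of this, up to retraction, for Hilbert schemes of points.

Nested Hilbert schemes lie between these two cases. For a partition $\lambda=(n_1,\ldots,n_s)$, the scheme $\Hilb^\lambda(S)$ parametrizes chains $Z_1\supseteq\cdots\supseteq Z_s$ of finite subschemes of $S$ with $\deg Z_j=n_j$. It is rarely smooth \cite{Cheah}. Its singularities are known to be rational, hence Cohen--Macaulay, for $\lambda=(n,1)$ \cite{Song}, for $\lambda=(n,n-1,n-2)$ and $(n,n-1,1)$ \cite{RT}, and for $\lambda=(n,2)$ by the main theorem of Ramkumar and Sammartano \cite{RS}. All two-step schemes are irreducible \cite{GRS}.

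Longer chains are less well behaved. Reducible examples were found by Ryan and Taylor \cite{RT}, then with five steps in \cite[Proposition 3.7]{RS}, and with four steps in \cite{TwoStep}. Methods for producing non-reduced components appear in \cite{Recurrent,GL}. Ramkumar and Sammartano observed that nested Hilbert schemes seem to interpolate between smooth spaces and arbitrarily singular ones, and they stressed how hard it is to decide even whether a given one is reduced. This raises two questions. Which nested Hilbert schemes are reduced? Do all singularities occur once the chains are long enough?

Our main result addresses both questions, for all $\lambda$ at once. Recall that the \emph{smoothable component} of $\Hilb^\lambda(S)$ is the closure of the locus of chains of reduced subschemes. It has dimension $2n_1$.

\begin{thm}\label{Main}
Let $S$ be a smooth connected surface over an algebraically closed field $\kk$, let $\lambda=(n_1,\ldots,n_s)$ be a partition, and let $H=\Hilb^\lambda(S)$.
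\begin{enumerate}
\item Every irreducible component $V\subseteq H$ other than the smoothable one is generically non-reduced. More precisely, $\dim T_zH\geq \dim V+3$ for all $z\in V$.
\item Assume $\ch(\kk)=0$. The scheme $H$ is reduced at a point $z$ if and only if the smoothable component is the only component through $z$. In this case, $H$ is Cohen--Macaulay at $z$.
\item Assume $\ch(\kk)=0$. The scheme $H$ is reduced if and only if it is irreducible, and it is Cohen--Macaulay if and only if $\dim H=2n_1$.
\end{enumerate}
\end{thm}

Thus, reducedness and the Cohen--Macaulay property are determined by the underlying topological space. In characteristic $0$, each of the irreducibility theorems in \cite{GRS,RS,RT} now shows that the scheme in question is integral and Cohen--Macaulay. Item (1) also shows that the criterion of trivial negative tangents \cite{Elementary,Recurrent}, the usual way to detect reduced elementary components, cannot detect a non-smoothable component on a surface.

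The theorem gives a negative answer to the second question. A \emph{singularity type} is a class of pointed $\kk$-schemes of finite type under the equivalence relation generated by smooth morphisms.

\begin{cor}\label{Murphy}
Murphy's law fails for nested Hilbert schemes of points on smooth surfaces. None of the following singularity types occurs on any $\Hilb^\lambda(S)$:
\begin{enumerate}
\item a reduced one that is not equidimensional, such as a plane meeting a line in a point;
\item a non-reduced Artinian one of embedding dimension at most $2$, such as $\Spec\,\kk[t]/(t^2)$;
\item if $\ch(\kk)=0$, a reduced one that is not Cohen--Macaulay, such as two planes meeting in a point.
\end{enumerate}
\end{cor}

Our second theorem concerns complete chains. It provides explicit non-smoothable components, and it shows that ``Cohen--Macaulay'' cannot be replaced by ``normal'' in Theorem \ref{Main}~(2). Set
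\begin{equation}\label{EqD}
D(n)=\max_{\nu\geq 1}\left\lfloor \frac{(\nu+1)n}{2}-\frac{\nu(\nu+2)(2\nu+5)}{24}\right\rfloor,
\end{equation}
so that $D(n)\sim\frac{\sqrt2}{3}n^{3/2}$.

\begin{thm}\label{Complete}
In any characteristic, $\Hilb^{(n,n-1,\ldots,1)}(S)$ has dimension $\max\{2n,\,D(n)+2\}$. It is normal if and only if $n\leq 18$, reduced if and only if $n\leq 19$, and Cohen--Macaulay if and only if $n\leq 20$.
\end{thm}

Since every chain can be refined to a complete one, this is also the largest dimension of a nested Hilbert scheme with $n_1=n$.

The idea behind Theorem \ref{Main}~(1) is as follows. A chain of ideals $I_1\subseteq\cdots\subseteq I_s\subseteq I_{s+1}=\kk[x,y]$ determines the modules $\kk[x,y]/I_1$ and $I_{j+1}/I_j$. The first-order deformations of these modules form a symplectic vector space, and those that come from deformations of the chain form a Lagrangian subspace. On the other hand, actual families of modules supported at one point account for strictly less than half of this space. A component consisting of chains supported at one point must therefore have tangent vectors that are not tangent to its reduction.

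Several ingredients come from earlier work. The description of $H$ by commuting matrices is due to Bulois and Evain \cite{BE}. The Lagrangian property is the infinitesimal form of a familiar fact in shifted symplectic geometry, see for example \cite{Safronov}; we give an elementary proof. The count of equations in Section \ref{SecEquations} is standard for commuting varieties, cf.\ \cite{GG}. Items (2) and (3) of Theorem \ref{Main} use the recent theorem of Sempliner and Yang \cite{SY} that the commuting scheme is Cohen--Macaulay. Theorem \ref{Main}~(1), Corollary \ref{Murphy}~(1) and (2), and Theorem \ref{Complete} do not depend on it.

\subsection{Organization}
Section \ref{SecPrelim} recalls the reduction to chains supported at the origin of $\AA^2$ and the link with commuting schemes. In Section \ref{SecEquations} we count local equations, which gives a lower bound for the dimension of components and a criterion for the Cohen--Macaulay property. Section \ref{SecTangent} contains the bound for tangent spaces and is the core of the paper. The two are combined in Section \ref{SecProof} to prove Theorem \ref{Main} and Corollary \ref{Murphy}. Theorem \ref{Complete} is proved in Section \ref{SecComplete}. In Section \ref{SecConclusions} we extend the main theorem to parabolic subalgebras of all reductive Lie algebras and list some open problems.

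\subsection{Notation}
The field $\kk$ is algebraically closed, of arbitrary characteristic unless stated otherwise. Surfaces are quasi-projective, and points are closed points. We write $R=\kk[x,y]$, $\mm=(x,y)$, and $\AA^2=\Spec(R)$. Partitions $\lambda=(n_1,\ldots,n_s)$ may have zeros and repeated entries; deleting these does not change $\Hilb^\lambda(S)$. We set $n=n_1$ and $n_{s+1}=0$. A point of $\Hilb^\lambda(\AA^2)$ is written as a chain of ideals $I_1\subseteq\cdots\subseteq I_s$, and we set $I_{s+1}=R$.

\section{Preliminaries}\label{SecPrelim}

A chain $Z_1\supseteq\cdots\supseteq Z_s$ is \textbf{irreducible} if $Z_1$ is supported at one point. An irreducible component of $\Hilb^\lambda(S)$ is \textbf{elementary} if it consists of irreducible chains. We use the following standard facts. See \cite[Section 2]{RS} and the proofs of \cite[Lemmas 2.6 and 4.4]{RS}, which apply to chains of any length.

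\begin{lemma}\label{Standard}
Let $S$ be a smooth connected surface.
\begin{enumerate}
\item The scheme $\Hilb^\lambda(S)$ is connected. The chains of reduced subschemes form a smooth irreducible open subset of dimension $2n$.
\item Each point of $\Hilb^\lambda(S)$ has a neighborhood with an \'etale morphism to $\Hilb^\lambda(\AA^2)$ that takes every chain to an isomorphic chain.
\item Taking unions defines an \'etale morphism from the open set of disjoint pairs of chains in $\Hilb^{\lambda'}(S)\times\Hilb^{\lambda''}(S)$ to $\Hilb^{\lambda'+\lambda''}(S)$.
\end{enumerate}
\end{lemma}

For a Lie algebra $\fa$, the \textbf{commuting scheme} $C(\fa)\subseteq\fa\times\fa$ is the closed subscheme defined by $[X,Y]=0$. A point $(X,Y)\in C(\gl_d)$ is the same as an $R$-module structure on $\kk^d$.

\begin{thm}\label{Commuting}
\leavevmode
\begin{enumerate}
\item \cite{MT} The scheme $C(\gl_d)$ is irreducible of dimension $d^2+d$.
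\item \cite{Richardson} If $\ch(\kk)=0$ and $\fg$ is reductive, then $C(\fg)$ is irreducible of dimension $\dim\fg+\mathrm{rank}\,\fg$.
\item \cite{SY} If $\ch(\kk)=0$ and $\fg$ is reductive, then $C(\fg)$ is Cohen--Macaulay.
\end{enumerate}
\end{thm}

For $\gl_d$, item (3) is the Artin--Hochster conjecture, see also \cite{SXY}. Ginzburg \cite{Ginzburg} had proved it for the normalization of $C(\fg)$.

Given $\lambda$, fix a flag $0=E_0\subseteq E_1\subseteq\cdots\subseteq E_s=\kk^n$ with $\dim E_j=n-n_{j+1}$. Let $P\subseteq\GL_n$ be its stabilizer and $\fp\subseteq\fg=\gl_n$ the Lie algebra of $P$. We write
\[
\fp=\fl\oplus\fu,\qquad \fl=\bigoplus_{j=1}^s\gl(E_j/E_{j-1}),
\]
where $\fu$ is the nilradical, and we denote the projection $\fp\to\fl$ by $a\mapsto\bar a$.

\begin{lemma}[cf.\ \cite{BE}]\label{Torsor}
Let $\wH\subseteq C(\fp)\times\kk^n$ be the open subscheme of triples $(X,Y,w)$ such that $w$ generates $\kk^n$ as an $R$-module. There is a principal $P$-bundle $\pi:\wH\to\Hilb^\lambda(\AA^2)$. If $\pi(X,Y,w)$ is the chain $I_1\subseteq\cdots\subseteq I_s$, then $\kk^n\cong R/I_1$ and $E_j/E_{j-1}\cong I_{j+1}/I_j$ as $R$-modules.
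\end{lemma}

\begin{proof}
Let $A$ be a $\kk$-algebra. An $A$-point of $\Hilb^\lambda(\AA^2)$ is a chain of ideals $I_j\subseteq A[x,y]$ with $A[x,y]/I_j$ locally free of rank $n_j$. The isomorphisms $A[x,y]/I_1\cong A^n$ that carry $I_{j+1}/I_1$ to $E_j\otimes A$ for all $j$ form a principal $P$-bundle. Such an isomorphism gives an $A$-point of $\wH$: take for $X,Y$ the multiplications by $x,y$, and for $w$ the class of $1$. Conversely, an $A$-point $(X,Y,w)$ of $\wH$ gives the ideals $I_j=\{f : f(X,Y)w\in E_{j-1}\otimes A\}$ and the isomorphism $f\mapsto f(X,Y)w$. These constructions are inverse to each other.
\end{proof}

\section{Local equations}\label{SecEquations}

In this section we show that nested Hilbert schemes are Cohen--Macaulay wherever their dimension is as small as possible.

\begin{prop}\label{Expected}
Let $H=\Hilb^\lambda(S)$.
\begin{enumerate}
\item Every irreducible component of $H$ has dimension at least $2n$.
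\item Let $z\in H$ be a point with $\dim_zH=2n$. If $\ch(\kk)=0$, then $H$ is Cohen--Macaulay at $z$. If $\lambda=(n,n-1,\ldots,1)$, then $H$ is a local complete intersection at $z$ in any characteristic.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{Standard}~(2), we may take $S=\AA^2$. Let $z=\pi(X,Y,w)$. The morphisms $H\leftarrow\wH\to C(\fp)$ are smooth, of relative dimensions $\dim\fp$ and $n$. Hence $(H,z)$ and $(C(\fp),(X,Y))$ have the same singularity type, and
\[
\dim_zH-2n=\dim_{(X,Y)}C(\fp)-(\dim\fp+n).
\]
The component of $[X,Y]$ in $\fl$ is $[\bar X,\bar Y]$. Therefore $C(\fp)$ is cut out in $C(\fl)\times\fu\times\fu$ by the $\dim\fu$ remaining entries of $[X,Y]$. By Theorem \ref{Commuting}~(1), this ambient scheme is irreducible of dimension $\dim\fl+n+2\dim\fu$. By Krull's height theorem, all components of $C(\fp)$ have dimension at least $\dim\fp+n$, which proves (1).

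If $\ch(\kk)=0$, the ambient scheme is Cohen--Macaulay by Theorem \ref{Commuting}~(3). If $\lambda=(n,\ldots,1)$, then $\fl$ is abelian and the ambient scheme is an affine space. In either case, when $\dim_zH=2n$ the $\dim\fu$ equations form a regular sequence at $(X,Y)$. This proves (2).
\end{proof}

\section{Tangent spaces at irreducible chains}\label{SecTangent}

We now bound the tangent space of $\Hilb^\lambda(\AA^2)$ along any family of chains supported at the origin. The bound involves the following invariant.

\begin{definition}
Let $N$ be an $R$-module of finite length supported at the origin. Its Hilbert function is $h(i)=\dim\mm^iN/\mm^{i+1}N$, where $\mm^iN=N$ for $i\leq 0$. The \textbf{defect} of $N$ is
\[
\delta(N)=\delta(h)=\frac12\sum_{i\in\Z}\big(h(i)-h(i-1)\big)^2=\sum_i h(i)^2-\sum_i h(i)h(i+1).
\]
\end{definition}

If $N\neq0$, then $\delta(N)\geq1$, with equality exactly when $h=(1,1,\ldots,1)$.

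\begin{thm}\label{Tangent}
Let $W\subseteq H=\Hilb^\lambda(\AA^2)$ be an irreducible closed set of chains supported at the origin. For a general point $z=(I_1\subseteq\cdots\subseteq I_s)$ of $W$, we have
\[
\dim T_zH\ \geq\ \dim W+\delta(R/I_1)+\sum_{j=1}^s\delta(I_{j+1}/I_j).
\]
\end{thm}

The proof compares two subspaces of a Koszul cohomology group. Let $\fa$ be a finite-dimensional vector space with two commuting operators $\xi,\eta$. We write $H^0(\fa),H^1(\fa),H^2(\fa)$ for the cohomology of the complex
\[
\fa\xrightarrow{\ d^0\ }\fa\oplus\fa\xrightarrow{\ d^1\ }\fa,
\qquad d^0(a)=(\xi a,\eta a),\quad d^1(u,v)=\xi v-\eta u,
\]
and we set $Z^1(\fa)=\ker d^1$. Give $\fa^*$ the operators $-\xi^*,-\eta^*$. Up to signs, the complexes of $\fa$ and $\fa^*$ are dual to each other, the middle terms being paired by
\begin{equation}\label{EqOmega}
\omega\big((u,v),(u',v')\big)=\langle u,v'\rangle-\langle v,u'\rangle .
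\end{equation}
Thus $H^i(\fa^*)\cong H^{2-i}(\fa)^*$, naturally in $\fa$.

We always take $\xi=\ad\,X$ and $\eta=\ad\,Y$ for a commuting pair $(X,Y)$. If $\fa$ is a Lie algebra containing $X$ and $Y$, then $Z^1(\fa)$ is the tangent space to $C(\fa)$ at $(X,Y)$. If $N$ is the $R$-module defined by $(X,Y)$, then $H^0(\gl(N))=\End_R(N)$. The trace form identifies $\gl(N)$ with its dual, and the complex has Euler characteristic zero, so
\begin{equation}\label{EqH1}
\dim H^1(\gl(N))=2\dim\End_R(N).
\end{equation}

\subsection{A Lagrangian subspace}
Fix $(X,Y)\in C(\fp)$. Consider the Lie algebra $\fd=\fg\oplus\fl$ with the nondegenerate invariant form
\[
\big\langle(a,b),(a',b')\big\rangle=\tr(aa')-\tr(bb'),
\]
and the embedding $\iota:\fp\to\fd$ given by $\iota(a)=(a,\bar a)$. We give $\fd$ the operators $\ad\,\iota(X)$ and $\ad\,\iota(Y)$. The form identifies $\fd$ with $\fd^*$, so \eqref{EqOmega} is a nondegenerate alternating form on $H^1(\fd)$.

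\begin{lemma}\label{Lagrangian}
The image of $H^1(\fp)\to H^1(\fd)$ equals its own orthogonal with respect to $\omega$. In particular, its dimension is $\frac12\dim H^1(\fd)$.
\end{lemma}

\begin{proof}
For $a,a'\in\fp$ we have $\tr(aa')=\tr(\bar a\bar a')$, so $\iota(\fp)$ is isotropic. Moreover, $\dim\fd=\dim\fg+\dim\fl=2\dim\fp$. Therefore the sequence
\[
0\longrightarrow\fp\xrightarrow{\ \iota\ }\fd\cong\fd^*\xrightarrow{\ \iota^*\ }\fp^*\longrightarrow0
\]
is exact. Its maps commute with the two operators, so $H^1(\fp)\to H^1(\fd)\to H^1(\fp^*)$ is exact. By naturality of the duality, the second map is the transpose of the first. Hence its kernel is the orthogonal of the image of the first.
\end{proof}

\subsection{Families with constant Hilbert function}
Let $N$ be a module of finite length supported at the origin, defined by $(X,Y)\in C(\gl(N))$. For $j\in\Z$, put
\[
\fq_j=\{a\in\gl(N) : a(\mm^iN)\subseteq\mm^{i+j}N\text{ for all }i\}.
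\]
Then $X,Y\in\fq_1$ and $\End_R(N)\subseteq\fq_0$. The orthogonal of $\fq_j$ for the trace form is $\fq_{1-j}$. Also, $\fq_j/\fq_{j+1}$ is the space of linear endomorphisms of degree $j$ of $\gr_\mm(N)$. In particular,
\begin{equation}\label{EqDefect}
\dim\fq_0/\fq_1-\dim\fq_1/\fq_2=\delta(N).
\end{equation}

\begin{lemma}\label{Surjective}
The map $d^1:\fq_1\oplus\fq_1\to\fq_2$ is surjective. Its kernel has dimension $\dim\fq_0-\delta(N)$.
\end{lemma}

\begin{proof}
Let $0\neq\phi\in\gl(N)$ be orthogonal to $[X,\fq_1]+[Y,\fq_1]$. We must show that $\phi\in\fq_2^\perp=\fq_{-1}$. By invariance of the trace form, $[X,\phi]$ and $[Y,\phi]$ lie in $\fq_1^\perp=\fq_0$. Let $j$ be maximal with $\phi\in\fq_j$, and suppose that $j\leq-2$. Then $[X,\phi],[Y,\phi]\in\fq_{j+2}$, so $\phi$ induces a nonzero $R$-linear endomorphism of $\gr_\mm(N)$ of degree $j$. This is impossible, because $\gr_\mm(N)$ is generated in degree $0$ and vanishes in negative degrees.

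It follows that the kernel has dimension $2\dim\fq_1-\dim\fq_2$. By \eqref{EqDefect}, this equals $\dim\fq_0-\delta(N)$.
\end{proof}

\begin{lemma}\label{Deficient}
Let $B$ be a reduced $\kk$-scheme of finite type. Let $B\to C(\gl_d)$ be a family of modules supported at the origin, all with the same Hilbert function, and let $N$ be the module at $b\in B$. The induced map $T_bB\to H^1(\gl(N))$ has rank at most $\dim\End_R(N)-\delta(N)$.
\end{lemma}

\begin{proof}
Denote the family by $\mathcal N=\mathcal O_B^d$, with operators $X,Y$. For each $i$, the sheaf $\mathcal N/\mm^i\mathcal N$ has fibers of constant dimension, so it is locally free because $B$ is reduced. Thus the sheaves $\mm^i\mathcal N$ form a flag of subbundles. After shrinking $B$, there is a morphism $g:B\to\GL_d$ with $g(b)=1$ that carries the constant flag $\mm^iN\otimes\mathcal O_B$ to this one.

The pair $(g^{-1}Xg,g^{-1}Yg)$ takes values in $\fq_1\oplus\fq_1$. Its derivative along a tangent vector at $b$ differs from that of $(X,Y)$ by an element of the image of $d^0$. Hence the image of $T_bB$ in $H^1(\gl(N))$ lies in the image of the kernel $K$ of Lemma \ref{Surjective}. The subspace $d^0(\fq_0)\subseteq K$ maps to zero, and it has dimension $\dim\fq_0-\dim\End_R(N)$. So the image of $K$ has dimension at most $\dim\End_R(N)-\delta(N)$.
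\end{proof}

Lemma \ref{Surjective} also yields the dimension formula of Brian\c{c}on and Iarrobino \cite{Briancon,Iarrobino}. We include the argument because we need the formula in every characteristic.

\begin{cor}\label{Strata}
Let $h$ be the Hilbert function of $R/I$ for some $\mm$-primary ideal $I$ of colength $n$. The $\mm$-primary ideals with this Hilbert function form a subset of $\Hilb^n(\AA^2)$ of pure dimension $n-\delta(h)$.
\end{cor}

\begin{proof}
Fix a filtration of $\kk^n$ with quotients of dimensions $h(i)$, and define the spaces $\fq_j$ with respect to it. Consider the commuting pairs in $\fq_1\oplus\fq_1$ for which it is the $\mm$-adic filtration; this is an open condition. By Lemma \ref{Surjective}, the commutator map $\fq_1\oplus\fq_1\to\fq_2$ is smooth at these pairs, so they form a smooth variety of pure dimension $\dim\fq_0-\delta(h)$. The choice of a cyclic vector adds $n$ to the dimension. The ideals in question are the orbits of such triples under the stabilizer of the filtration, which acts freely and has dimension $\dim\fq_0$.
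\end{proof}

\begin{proof}[Proof of Theorem \ref{Tangent}]
Write $N_0=R/I_1$ and $N_j=I_{j+1}/I_j$ for $1\leq j\leq s$. Replace $W$ by a dense open subset on which the Hilbert functions of all the $N_j$ are constant. Let $\wW=\pi^{-1}(W)$ with its reduced structure, and choose $\tilde z=(X,Y,w)\in\wW$ over $z$. Since $\pi$ is smooth,
\begin{equation}\label{EqLift}
\dim T_zH-\dim W=\dim T_{\tilde z}\wH-\dim\wW\ \geq\ \dim T_{\tilde z}\wH-\dim T_{\tilde z}\wW.
\end{equation}
By Lemma \ref{Torsor}, we have $\fd=\bigoplus_{j=0}^s\gl(N_j)$. Consider the linear map
\[
\theta:\ T_{\tilde z}\wH=Z^1(\fp)\oplus\kk^n\longrightarrow H^1(\fp)\longrightarrow H^1(\fd)=\bigoplus_{j=0}^sH^1(\gl(N_j)),
\]
where the first arrow is the natural surjection. By Lemma \ref{Lagrangian} and \eqref{EqH1},
\[
\dim\theta\big(T_{\tilde z}\wH\big)=\sum_{j=0}^s\dim\End_R(N_j).
\]
Applying Lemma \ref{Deficient} to each of the $s+1$ families of modules over $\wW$, we get
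\[
\dim\theta\big(T_{\tilde z}\wW\big)\leq\sum_{j=0}^s\big(\dim\End_R(N_j)-\delta(N_j)\big).
\]
Hence $T_{\tilde z}\wW$ has codimension at least $\sum_j\delta(N_j)$ in $T_{\tilde z}\wH$, and the theorem follows from \eqref{EqLift}.
\end{proof}

\begin{remark}
The bound can be attained. Take $\lambda=(n,\ldots,1)$, and let $W$ be the closure of the curvilinear chains. Then $\dim W=n-1$ and all $n+1$ defects equal $1$, so the bound is $2n$. A curvilinear chain is a smooth point of the smoothable component.
\end{remark}

\section{Non-reducedness and proof of the main theorem}\label{SecProof}

We first treat elementary components.

\begin{prop}\label{ElementaryExcess}
Let $n_1>\cdots>n_s>0$ with $n=n_1\geq2$, and let $V$ be an elementary component of $H=\Hilb^\lambda(\AA^2)$. Then $s\geq3$, and $\dim T_zH\geq\dim V+s$ for all $z\in V$.
\end{prop}

\begin{proof}
The component $V$ is stable under translations, and every chain in $V$ has a unique translate supported at the origin. So there is an irreducible closed set $W\subseteq V$ of chains supported at the origin whose translates are dense in $V$, and $\dim W=\dim V-2$. By Proposition \ref{Expected}~(1), we have $\dim W\geq2n-2$.

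By Corollary \ref{Strata}, the $\mm$-primary ideals of colength $n_j$ form a family of dimension at most $n_j-1$. Hence $\dim W\leq\sum_j(n_j-1)$. This sum is less than $2n-2$ when $s\leq2$, so $s\geq3$.

Let $z$ be a general point of $W$. If $\delta(R/I_1)=1$, then $R/I_1\cong\kk[t]/(t^n)$. In this case $I_1$ determines the chain, so $\dim W\leq n-1$, a contradiction. Thus $\delta(R/I_1)\geq2$. The $s$ modules $I_{j+1}/I_j$ are nonzero, so Theorem \ref{Tangent} gives
\[
\dim T_zH\geq\dim W+2+s=\dim V+s.
\]
By translation, this holds on a dense subset of $V$. By upper semicontinuity, it holds on all of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
(1) By Lemma \ref{Standard}~(2) and semicontinuity, we may assume that $S=\AA^2$ and that $z$ is a general point of $V$. Thus $z$ lies on no other component, $V_{\mathrm{red}}$ is smooth at $z$, and the number $r$ of points in the support of $z$ is maximal among the chains in $V$.

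Write $z$ as a disjoint union of irreducible chains $z_1,\ldots,z_r$, where $z_i$ is a point of a nested Hilbert scheme $H_i$. By Lemma \ref{Standard}~(3), a neighborhood of $(z_1,\ldots,z_r)$ in $H_1\times\cdots\times H_r$ is \'etale over $H$. Therefore each $(H_i)_{\mathrm{red}}$ is smooth at $z_i$, so $z_i$ lies on a unique component $V_i$ of $H_i$, and
\begin{equation}\label{EqAdditive}
\dim T_zH-\dim V=\sum_{i=1}^r\big(\dim T_{z_i}H_i-\dim V_i\big).
\end{equation}
All terms of this sum are nonnegative. Each $V_i$ is elementary, since otherwise $V$ would contain chains with more than $r$ points in their support. As $V$ is not the smoothable component, $z$ is not a chain of reduced subschemes. So the largest member of some $z_i$ has length at least $2$. After deleting zeros and repetitions from the partition of $H_i$, Proposition \ref{ElementaryExcess} shows that the corresponding term of \eqref{EqAdditive} is at least $3$.

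A generically reduced component contains smooth points of $H$, so $V$ is generically non-reduced.

(2) If $H$ is reduced at $z$, then every component through $z$ is generically reduced. By (1), there is only the smoothable one. Conversely, suppose that the smoothable component is the only one through $z$. Then $\dim_zH=2n$, so $\mathcal O_{H,z}$ is Cohen--Macaulay by Proposition \ref{Expected}~(2). It is generically reduced by Lemma \ref{Standard}~(1), and therefore it is reduced.

(3) The first equivalence follows from (2). If $\dim H=2n$, then $H$ is Cohen--Macaulay by Proposition \ref{Expected}. Conversely, if $H$ is Cohen--Macaulay, then it is equidimensional because it is connected. Hence it has the dimension of its smoothable component.
\end{proof}

\begin{remark}\label{AnyChar}
We used $\ch(\kk)=0$ only through Proposition \ref{Expected}~(2). Hence, for $\lambda=(n,n-1,\ldots,1)$, all of Theorem \ref{Main} holds in any characteristic.
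\end{remark}

\begin{proof}[Proof of Corollary \ref{Murphy}]
For a pointed scheme $(H,z)$, the properties of being reduced, generically reduced, equidimensional, or Cohen--Macaulay at $z$ depend only on the singularity type. So does the number $\dim T_zH-\dim_zH$.

Let $H$ be a nested Hilbert scheme. If it is reduced at $z$, then only one component passes through $z$ by Theorem \ref{Main}~(1), which excludes the types in (1). The types in (3) are excluded by Theorem \ref{Main}~(2). Finally, suppose that $(H,z)$ has the type of a non-reduced Artinian scheme of embedding dimension $e$. Then $H$ is equidimensional at $z$, and $z$ lies on a generically non-reduced component $V$. This is not the smoothable component, so $e=\dim T_zH-\dim V\geq3$.
\end{proof}

\section{Complete chains}\label{SecComplete}

In this section we prove Theorem \ref{Complete}. Most of the work goes into the punctual case.

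\begin{prop}\label{Punctual}
The chains in $\Hilb^{(n,n-1,\ldots,1)}(\AA^2)$ that are supported at the origin form a closed set of dimension $D(n)$.
\end{prop}

Recall that the Hilbert functions of the quotients of $R$ by $\mm$-primary ideals of order $\nu$ are exactly the finitely supported sequences
\begin{equation}\label{EqShape}
h=(1,2,\ldots,\nu,h_1,h_2,\ldots)\qquad\text{with}\qquad \nu\geq h_1\geq h_2\geq\cdots\geq0,
\end{equation}
see \cite{Iarrobino}.

\begin{lemma}\label{Flags}
Let $I$ be an $\mm$-primary ideal, and let $h$ be the Hilbert function of $A=R/I$. The complete chains with $I_1=I$ form a set of dimension $\sum_i\binom{h(i)}2$.
\end{lemma}

\begin{proof}
Every subspace between $\mm^{i+1}A$ and $\mm^iA$ is an ideal. So the chains that refine the $\mm$-adic filtration of $A$ form a product of complete flag varieties, which has the stated dimension.

We prove the upper bound by induction on the colength. The ideal $I_2/I_1$ is a line in the socle of $A$. Let $i$ be maximal such that this line lies in $\mm^iA$. The Hilbert function of $R/I_2$ is obtained from $h$ by lowering $h(i)$ by one, which lowers the stated sum by $h(i)-1$. Therefore it suffices to prove that
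\begin{equation}\label{EqSocle}
\dim\big(\soc(A)\cap\mm^iA\big)\leq h(i).
\end{equation}

Write $\gr_\mm(A)=R/I^*$, let $\nu$ be the order of $I$, and put $U_j=\{f\in R_j : xf,yf\in I^*\}$. The initial form of a socle element of $A$ of order $j$ lies in $U_j/I^*_j$. Since $U_j=0$ for $j<\nu-1$, we have $i\geq\nu-1$.

Now let $j\geq\nu-1$, so that $I^*_{j+1}\neq0$. Every nonzero subspace $U\subseteq R_j$ satisfies $\dim(xU+yU)>\dim U$. Hence $\dim U_j\leq\dim I^*_{j+1}-1$, which is equivalent to
\[
\dim U_j/I^*_j\leq h(j)-h(j+1).
\]
Summing over $j\geq i$ gives \eqref{EqSocle}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Punctual}]
By Corollary \ref{Strata} and Lemma \ref{Flags}, the dimension is the maximum of the integer
\[
\Phi(h)=n-\delta(h)+\sum_i\binom{h(i)}2
\]
over the sequences \eqref{EqShape} with sum $n$. Put $h_0=\nu$ and $e_i=h_{i-1}-h_i$ for $i\geq1$. Then $\sum e_i=\nu$ and $2\delta(h)=\nu+\sum e_i^2$. Moreover,
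\[
\sum_{i\geq1}h_i^2=\nu\sum_{i\geq1}h_i-\sum_{i\geq1}h_i(\nu-h_i)
=\nu\left(n-\binom{\nu+1}2\right)-\sum_{i<j}(j-i)e_ie_j.
\]
Substituting, we find
\begin{equation}\label{EqPhi}
\Phi(h)=g_\nu(n)-\frac12\left(\sum_ie_i^2+\sum_{i<j}(j-i)e_ie_j-\frac34\nu^2\right),
\end{equation}
where
\[
g_\nu(n)=\frac{(\nu+1)n}2-c_\nu,\qquad c_\nu=\frac{\nu(\nu+2)(2\nu+5)}{24}.
\]
Since the $e_i$ are nonnegative,
\[
\sum_ie_i^2+\sum_{i<j}(j-i)e_ie_j\ \geq\ \nu^2-\sum_ie_ie_{i+1}\ \geq\ \nu^2-\Big(\sum_{i\text{ odd}}e_i\Big)\Big(\sum_{i\text{ even}}e_i\Big)\ \geq\ \frac34\nu^2.
\]
Thus $\Phi(h)\leq\lfloor g_\nu(n)\rfloor\leq D(n)$.

It remains to attain the bound. This is clear for $n=1$, so assume $n\geq2$. Choose $\nu\geq1$ maximizing $g_\nu(n)$, and set $\sigma=n-\binom{\nu+1}2$. We have $g_\nu(n)\geq g_{\nu\pm1}(n)$, where for $\nu=1$ we use $n\geq2$. These two inequalities read
\[
\frac\nu2+\frac14\leq\sigma\leq\frac{3\nu}2+\frac74.
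\]
Pick an integer $\tau\equiv\sigma\pmod2$ with $|\tau-\frac\nu2|\leq1$. The integers $a=\frac{\sigma+\tau}2$ and $b=\frac{\sigma-\tau}2$ then satisfy $\nu+1\geq a\geq b\geq0$. Hence
\begin{equation}\label{EqOptimal}
h=(1,2,\ldots,\nu,a,b)
\end{equation}
is a Hilbert function with sum $n$. The identity \eqref{EqPhi} does not use the signs of the $e_i$, so it also applies when $a=\nu+1$. It gives
\[
\Phi(h)=g_\nu(n)-\tfrac12\big(\tau-\tfrac\nu2\big)^2\geq g_\nu(n)-\tfrac12.
\]
As $\Phi(h)$ is an integer, it equals $\lfloor g_\nu(n)\rfloor=D(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Complete}]
Let $H=\Hilb^{(n,\ldots,1)}(S)$. Stratify $H$ by the lengths $m_1,\ldots,m_r$ of the connected components of $Z_1$. A chain in such a stratum is given by $r$ points of $S$, a complete chain at each of them, and one of finitely many ways to interleave these chains. By Proposition \ref{Punctual}, the stratum has dimension $2n+\sum_i\psi(m_i)$, where
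\[
\psi(m)=D(m)+2-2m=\max_{\nu\geq1}\left\lfloor\frac{(\nu-3)m}2+2-c_\nu\right\rfloor .
\]
For $\nu=1,\ldots,5$, the quantities inside the floor are
\[
\tfrac98-m,\qquad-\tfrac m2-1,\qquad-\tfrac{39}8,\qquad\tfrac m2-11,\qquad m-\tfrac{159}8.
\]
Since $c_{\nu+1}-c_\nu=\frac18(2\nu^2+8\nu+7)$, larger $\nu$ give smaller values when $m\leq24$. We obtain the following table.
\[
\begin{array}{c|cccccc}
m&1&2&3,\ldots,18&19&20&\geq21\\ \hline
\psi(m)&0&-1&\leq-2&-1&0&\geq1
\end{array}
\]

\emph{Dimension.} We must show that $\sum_i\psi(m_i)\leq\max\{0,\psi(n)\}$. Discard the terms that are not positive, and assume that some remain. Each remaining $\psi(m_i)$ is attained at some $\nu_i\geq4$, and $c_{\nu_i}>2$. If $\nu$ is the largest of the $\nu_i$, then the sum is at most $\frac{(\nu-3)n}2+2-c_\nu$. Being an integer, it is at most $\psi(n)$.

\emph{Reducedness and the Cohen--Macaulay property.} We have $\dim H=2n$ exactly when $n\leq20$. If $n\leq19$, all strata except the one of reduced chains have dimension less than $2n$, so $H$ is irreducible by Proposition \ref{Expected}~(1). If $n\geq20$, the irreducible chains form a proper closed subset of dimension at least $2n$, so $H$ is reducible. Now apply Theorem \ref{Main}~(3) and Remark \ref{AnyChar}.

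\emph{Normality.} If $n\leq18$, then $H$ is Cohen--Macaulay, and the strata of codimension at most $1$ have all $m_i\leq2$. They consist of smooth points by Lemma \ref{Standard}~(3), because $\Hilb^{(2,1)}(S)$ is smooth \cite{Cheah}. So $H$ is normal by Serre's criterion. If $n=19$, the irreducible chains form a closed set of codimension $1$. Along a component of this set of maximal dimension, Theorem \ref{Tangent} gives $\dim T_zH\geq D(19)+20=55>38$. So $H$ is singular in codimension $1$. If $n\geq20$, then $H$ is not reduced.
\end{proof}

\begin{example}
Let $n\geq20$, and let $h$ be as in \eqref{EqOptimal}. Consider the translates of the chains in which $R/I_1$ has Hilbert function $h$ and the ideals $I_j$ refine the $\mm$-adic filtration of $R/I_1$. They form a set of pure dimension $D(n)+2=\dim H$, so its closure is a union of elementary components.

For $n=20$ we get $h=(1,2,3,4,5,4,1)$, with $\delta(h)=8$. By Theorem \ref{Tangent}, the local ring of $H$ at the generic point of such a component has embedding dimension at least $8+20-2=26$. By Proposition \ref{Expected}, this Artinian ring is a complete intersection, so its length is at least $2^{26}$. Thus the first reducible scheme of complete chains already has a component of multiplicity at least $2^{26}$.
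\end{example}

\section{Conclusions and open problems}\label{SecConclusions}

Theorem \ref{Main} splits a nested Hilbert scheme in characteristic $0$ into two parts: the non-smoothable components, where it is nowhere reduced, and their complement, which is integral and Cohen--Macaulay. We end with an extension of this result and with questions about each part.

\subsection{Parabolic subalgebras}
Lemma \ref{Lagrangian} holds for any reductive Lie algebra, with the trace form replaced by a nondegenerate invariant form. This leads to the following statement.

\begin{prop}
Assume $\ch(\kk)=0$. Let $P$ be a parabolic subgroup of a connected reductive group, let $\fp\subseteq\fg$ be the corresponding Lie algebras, and let $\ft\subseteq\fp$ be a Cartan subalgebra of $\fg$. The closure of $P\cdot(\ft\times\ft)$ is the only generically reduced component of $C(\fp)$. The scheme $C(\fp)$ is reduced if and only if it is irreducible, and in this case it is Cohen--Macaulay.
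\end{prop}

\begin{proof}
The pairs with $X$ regular semisimple form a smooth irreducible open subset of dimension $\dim\fp+\dim\ft$, whose closure is that of $P\cdot(\ft\times\ft)$. Let $V$ be any generically reduced component, and let $(X,Y)\in V$ be general. We show by induction on $\dim\fg$ that $(X,Y)$ lies in this closure.

Suppose that the semisimple part of $X$ is not central. Let $\fg'$ be its centralizer, and let $\fp'=\fp\cap\fg'$, a parabolic subalgebra of $\fg'$. Over the open subset of $\fp'$ whose elements act invertibly on $\fp/\fp'$, the action map $P\times\fp'\to\fp$ is smooth, and the pullback of $C(\fp)$ along it is $P\times C(\fp')$. This open subset contains $X$. So $(X,Y)$ is a smooth point of $C(\fp')$, and induction applies.

Otherwise, the first entry of every pair in $V$ is the sum of a central and a nilpotent element. The same holds for the second entry, because the connected group $\GL_2$ acts on pairs and preserves $V$. If $\fp=\fg$, we are done by Theorem \ref{Commuting}~(2). If not, choose an element $t\in[\fg,\fg]$ in the center of a Levi factor $\fl$ with $\langle t,t\rangle\neq0$. The functions $\langle t,\bar X\rangle$ and $\langle t,\bar Y\rangle$ vanish on $V$. Since $C(\fp)$ is smooth at $(X,Y)$, their differentials vanish on $Z^1(\fp)$. Hence the image of $H^1(\fp)$ in $H^1(\fd)$ is orthogonal to the classes of $(t,0)$ and $(0,t)$ in $H^1(\fl)$. By Lemma \ref{Lagrangian}, this image contains both classes and is isotropic. But the two classes pair to $-\langle t,t\rangle\neq0$, a contradiction.

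Thus $C(\fp)$ is irreducible if it is reduced. If it is irreducible, then it is Cohen--Macaulay by Theorem \ref{Commuting}~(2) and (3) and the argument of Proposition \ref{Expected}. It is also generically reduced, and hence reduced.
\end{proof}

\subsection{The reduced structure}
All the obstructions in Corollary \ref{Murphy} depend on nilpotents. They do not pass to the reduction: for $n\geq21$, the scheme $\Hilb^{(n,\ldots,1)}(S)_{\mathrm{red}}$ is connected and not equidimensional. We have not been able to decide the following.

\begin{question}
Does every reduced singularity type defined over the prime field occur on some $\Hilb^\lambda(\AA^2)_{\mathrm{red}}$? In the opposite direction, is every irreducible component of $\Hilb^\lambda(\AA^2)$ unirational?
\end{question}

\subsection{Rational singularities}
By Theorem \ref{Complete}, an irreducible nested Hilbert scheme need not be normal. So the Cohen--Macaulay property in the main theorem of \cite{RS} extends to all irreducible nested Hilbert schemes, but the rationality of the singularities does not.

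\begin{question}
Assume $\ch(\kk)=0$. For which $n\leq18$ does $\Hilb^{(n,n-1,\ldots,1)}(S)$ have rational singularities?
\end{question}

\end{document}
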